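# Every nontrivial knot has 2-torsion in its singular instanton homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $I^\sharp(S^3,K;\mathbb Z)$ has 2-torsion for every nontrivial knot $K$. This is the instanton analogue of Shumakovitch's conjecture, and answers a question of Bhat, Li and Ye for knots in $S^3$. The proof extends to all knots a dichotomy that Baldwin and Vela-Vick found for fibered knots. As a by-product we prove Sivek's next-to-top rank conjecture in both instanton and Heegaard Floer theory.

## 1. Introduction

Shumakovitch conjectured that the Khovanov homology of every nontrivial knot has 2-torsion [Sh]. Khovanov homology abuts to Kronheimer and Mrowka's singular instanton homology $I^\sharp$ [KM3]. Bhat, Li and Ye asked whether $I^\sharp$ of a nontrivial knot always has 2-torsion [BLY, Question 1.1]. For knots in $S^3$ this was known for:

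- quasi-alternating knots (see [LY3, Appendix B]);
- knots of unknotting number one, and genus-one knots with nontrivial Alexander polynomial (Li–Ye [LY3]);
- fibered knots (Bhat–Li–Ye [BLY]).

We prove it for all knots. In the following theorems $K\subset S^3$ is a knot of genus $g\ge1$. We write $KHI(K,s)$ for its instanton knot homology in Alexander grading $s$, and put $n=\dim KHI(K,g)$. By [KM1], $n\ge1$.

**Theorem A.** *The group $I^\sharp(S^3,K;\mathbb Z)$ contains $(\mathbb Z/2)^n$. In particular, the unknot is the only knot in $S^3$ for which this group has no 2-torsion.*

The bound is attained by the trefoil. It follows from a theorem about Li and Ye's first differentials $d_1^\pm$ on $KHI(K)$, labelled so that they shift the grading by $\pm1$.

**Theorem B.** *The ranks of*
$$d_1^-:KHI(K,g)\to KHI(K,g-1)\quad\text{and}\quad d_1^+:KHI(K,g-1)\to KHI(K,g)$$
*add up to at least $n$. Both $d_1^+$ and $d_1^-$ are nonzero on $KHI(K)$, and $\dim KHI(K,g-1)\ge n$.*

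Let $\Psi$ and $\Phi$ be the length-one vertical and horizontal differentials on $\widehat{HFK}(K)$, over $\mathbb F_2$.

**Theorem C.** *The ranks of*
$$\Psi:\widehat{HFK}(K,g)\to\widehat{HFK}(K,g-1)\quad\text{and}\quad\Phi:\widehat{HFK}(K,g-1)\to\widehat{HFK}(K,g)$$
*add up to at least $\dim\widehat{HFK}(K,g)$. Both $\Phi$ and $\Psi$ are nonzero on $\widehat{HFK}(K)$, and $\dim\widehat{HFK}(K,g-1)\ge\dim\widehat{HFK}(K,g)$.*

The nonvanishing of these four maps answers [BLY, Question 1.13]. The last inequality is Sivek's conjecture [BV, Question 1.13]. It was known for fibered knots [BV], and over $\mathbb Q$ when the top group lies in one mod 2 grading [Ni]. It was also known for several other families, including closed 3-braids and knots of torsion order one; see [BW], [Zh] and the list in [Zh]. Nonvanishing of $KHI(K,g-1)$ was known for fibered knots [BS1] and knots of unknotting number one [BLY]. We do not prove Shumakovitch's original conjecture.

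**The idea.** Baldwin and Vela-Vick [BV] use the fact that a monodromy and its inverse cannot both be right-veering unless the monodromy is the identity. This gives a length-one differential at the extreme grading, for the knot or for its mirror.

A general knot has no monodromy, but one feature of the identity still makes sense: curves on the Seifert surface act nontrivially on Floer homology. We build a cobordism map which would be nonzero if the differentials were missing for both the knot and its mirror. We then factor this map through the action of a curve on the Seifert surface. For a knot in $S^3$, that action is zero.

The use of the homology action in the next-to-top grading is due to Ni [Ni]. Our new ingredient is a pair of Dehn twists on an auxiliary torus. It removes his parity hypothesis and makes the argument work in instanton theory.

## 2. Background

We use complex coefficients unless stated otherwise.

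**(I1) Functoriality** [KM1, §7]. Let $M$ be a closed oriented 3-manifold, and $w$ a 1-cycle meeting some oriented surface in each component an odd number of times. There is a finite-dimensional, relatively $\mathbb Z/8$-graded space $I(M)_w$, whose isomorphism type depends only on the class of $w$ mod 2.

It carries graded-commuting operators $\mu(x)$, linear in the class $x\in H_{\le2}(M)$. These are odd for curves and even for points and surfaces.

A cobordism $W$ with a relative 2-cycle $\nu$ induces a map, which up to sign depends only on $\nu$ mod 2. These maps obey the composition law, also when an end is empty or disconnected. They intertwine the operators of classes homologous in $W$, up to sign in the case of curves.

Our manifolds will have a distinguished surface class $[F]$. Write $\mathcal I_s(M,w)$ for the generalized $(2s,2)$-eigenspace of $(\mu(F),\mu(\mathrm{pt}))$, and put
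$$\mathcal I=\mathcal I_{g-1}.$$

**(I2) Floer's triangle** [Sc]. For a framed knot $k\subset M$ and a 1-cycle $w$ in its exterior, there is an exact triangle
$$I(M)\to I(M_0(k))\to I(M_1(k))\to I(M).$$
Two of the groups use $w$. The third, which we may choose freely, uses $w$ plus the core of its filling solid torus. The maps are induced by the 2-handle cobordisms, with 2-cycles equal to $w\times[0,1]$ over the exterior. If $[F]$ is represented in the exterior, the triangle restricts to each $\mathcal I_s$.

Taking $k$ to be an unknot gives
$$\dim\mathcal I(M\#(S^1\times S^2),w)\le2\dim\mathcal I(M,w).\tag{1}$$

**(I3) Eigenvalues** [KM1, Propositions 7.4 and 7.5], [BS1, Lemma 2.5]. Let $S$ be a closed surface of positive genus. The $(2g(S)-2,2)$-eigenspace of $(\mu(S),\mu(\mathrm{pt}))$ on $I(S\times S^1)_{\mathrm{pt}\times S^1}$ is one-dimensional.

Suppose $S\subset M$ and $w$ meets some torus an odd number of times. Then, on the 2-eigenspace of $\mu(\mathrm{pt})$, the eigenvalues of $\mu(S)$ are even integers of absolute value at most $2g(S)-2$. Opposite eigenvalues have equal multiplicity. Eigenspaces are always generalized eigenspaces.

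We also need the next-to-top eigenspace of a product.

**Lemma 2.1.** *Let $F$ have genus $g+1$, and let $\mathcal R=\mathcal I(F\times S^1,\mathrm{pt}\times S^1)$. Then*
$$\mathcal R=\mathbb C\cdot1\ \oplus\ \{\xi_c:c\in H_1(F;\mathbb C)\}\ \oplus\ \mathbb C\cdot\omega$$
*has dimension $2g+4$, and*
$$\mu(c)1=\xi_c,\qquad\mu(c)\xi_{c'}=(c\cdot c')\,\omega,\qquad\mu(c)\omega=0.$$

*Proof.* Put $G=g+1$. Muñoz [Mu] shows that the $\mathbb Z/4$-graded Floer ring of $F\times S^1$ is
$$\bigoplus_k\Lambda_0^kH_1(F)\otimes\mathbb C[\alpha,\beta,\gamma]/J_{G-k}.$$
Here $\Lambda_0^k$ is the primitive part, $\alpha=2\mu(F)$, $\beta=-4\mu(\mathrm{pt})$, and $\gamma$ is a nonzero multiple of the symplectic element of $\Lambda^2H_1(F)$. The ideals $J_r=(R_r^1,R_r^2,R_r^3)$ are given by $(R_0^1,R_0^2,R_0^3)=(1,0,0)$ and
$$R^1_{r+1}=\alpha R^1_r+r^2R^2_r,\qquad R^2_{r+1}=(\beta+(-1)^{r+1}8)R^1_r+\tfrac{2r}{r+1}R^3_r,\qquad R^3_{r+1}=\gamma R^1_r.$$

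He also shows that $\mathbb C[\alpha,\beta,\gamma]/J_r$ is a product of local rings $\mathcal O_{r,i}$ with $|i|<r$. On $\mathcal O_{r,i}$ the eigenvalue of $\alpha$ has modulus $4|i|$, and that of $\beta$ is $(-1)^i8$. The kernel of $\gamma$ is $J_{r-1}/J_r$.

As in [KM1, §7], the $\mathbb Z/8$-graded group is two copies of Muñoz's ring, with the operators rescaled by roots of unity. Therefore
$$\mathcal R\cong\mathcal O_{G,G-2}\oplus\big(H_1(F)\otimes\mathcal O_{G-1,G-2}\big),$$
and $\Lambda^2_0H_1(F)$ acts as zero on it.

By (I3), $\mathcal O_{G-1,G-2}=\mathbb C$. Hence $\gamma\mathcal O_{G,G-2}$ is one-dimensional. In $\mathcal O_{G,G-2}/(\gamma)$, the element $R^3_{G-1}$ vanishes and $\beta+(-1)^G8$ is a unit. The recursion then gives $R^1_{G-1}=R^2_{G-1}=0$, so this quotient is $\mathbb C$.

Thus $\mathcal O_{G,G-2}=\mathbb C[\gamma]/(\gamma^2)$. Take $\omega$ to be the appropriate multiple of $\gamma$. ∎

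## 3. A vanishing theorem

In this section $K$ is a knot in any closed oriented 3-manifold $Y$. It has exterior $X$ and a Seifert surface $\Sigma$ of genus $g\ge1$. We assume:

$$\text{some nonseparating curve }c_0\subset\Sigma\text{ is null-homologous in }X.\tag{$*$}$$

This is automatic for $Y=S^3$. Let $Y_0$ be the zero-surgery, $\hat\Sigma$ the capped-off surface, and $m$ a meridian in the interior of $X$. Using $\hat\Sigma$ as the distinguished surface, put
$$n_0=\dim\mathcal I(Y_0,m).$$

### 3.1. The manifolds

Let $T$ be a genus-one surface with one boundary component, containing curves $a,b$ that meet once. Form
$$P=X\cup(T\times S^1),\qquad F=\Sigma\cup T,$$
where $\partial T$ is glued to $\partial\Sigma$ and the circle factor is glued to the meridian. Let $Z=F\times[0,1]\subset P$ be a product neighbourhood of $F$, meeting $m$ in a vertical arc. Curves in $T$ are placed in $T\times\{1/2\}$ and given the surface framing.

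For $p\in\{a,b\}$, let $C_p$ be the compression body from $T$ to a disk, obtained by attaching a 3-dimensional 2-handle along $p$. Let $D(p,q)$ be the union of $C_p$ and the reverse of $C_q$ along that disk. Define $P(p,q)$ by replacing $T\times[0,1]\subset P$ with $D(p,q)$. Then $P(a,a)$ and $P(b,b)$ are the surgeries $P_0(a)$ and $P_0(b)$.

Cut the complement of $X$ in $P(p,q)$ along the middle disk. The result is $C_q\cup_TC_p$. Hence
$$P(p,q)=Y_0\#L(p,q),$$
where $L(p,q)$ denotes the manifold with genus-one Heegaard diagram $(p,q)$. It is $S^1\times S^2$ if $p=q$, and $S^3$ if $p$ and $q$ meet once. In $P(p,q)$ the surfaces $F$ and $\hat\Sigma$ are homologous.

Zero-surgery on a copy of $b$ in a collar of $T\subset C_a$ turns $C_a$ into $C_b$. Doing this on each side of $D(a,a)$ in turn gives 2-handle cobordism maps
$$\mathcal I(P(a,a),m)\xrightarrow{\ \pi\ }\mathcal I(P(a,b),m)\xrightarrow{\ \iota\ }\mathcal I(P(b,b),m),$$
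with 2-cycles $m\times[0,1]$. The middle space has dimension $n_0$.

The first handle is attached along a curve meeting the sphere of $S^1\times S^2$ once, so it cancels a 1-handle. Thus **$\pi$ is surjective**. The second is attached along a 0-framed unknot, so a 3-handle cancels it. Thus **$\iota$ is injective**.

Putting the extra core in (I2) on $P$, we obtain exact sequences
$$\mathcal I(P_{-1}(a),m)\xrightarrow{\ r\ }\mathcal I(P(a,a),m)\xrightarrow{\ u\ }\mathcal I(P,m+a),\tag{2}$$
$$\mathcal I(P,m+b)\xrightarrow{\ v\ }\mathcal I(P(b,b),m)\xrightarrow{\ j\ }\mathcal I(P_1(b),m).\tag{3}$$

### 3.2. A model computation

Let $N$ be obtained from $F\times S^1$ by $+1$-surgeries on $a$ and $b$, placed in different fibers. We also write $m$ for $\mathrm{pt}\times S^1$, with the point in $\Sigma$.

**Lemma 3.1.** *If $e\in\mathcal I(N,m)$ is killed by $\mu(c)$ for every $c\in H_1(\Sigma)$, then $e$ lies in the image of $\mu(c_0)$.*

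*Proof.* Let $N'=(F\times S^1)_1(a)$, so that $N=N'_1(b)$. Two surgery triangles give maps
$$\mathcal I(N,m)\xrightarrow{f_1}\mathcal I(N',m)\xrightarrow{f_2}\mathcal R.$$
The manifold $N'$ is the mapping torus of a Dehn twist along $a$, and $b$ meets its image under this twist once. Cutting along the middle disk as above identifies the third manifolds of the two triangles:
$$N'_0(b)=\hat\Sigma\times S^1,\qquad(F\times S^1)_0(a)=(\hat\Sigma\times S^1)\#(S^1\times S^2).$$

Put the extra cores on these two manifolds. Both cores are null-homologous. The first lies in $D^2\times S^1$ and misses a copy of $F$. The second bounds a punctured copy of $b\times S^1$. By (I3) and (1),
$$\dim\ker f_1+\dim\operatorname{coker}f_1=1,\qquad\dim\ker f_2+\dim\operatorname{coker}f_2\le2.$$

The curves $a$ and $b$ are null-homologous in $N$. So the image of $f_2f_1$ lies in
$$\ker\mu(a)\cap\ker\mu(b)=\{\xi_c:c\in H_1(\Sigma;\mathbb C)\}\oplus\mathbb C\omega,$$
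which has codimension 3 in $\mathcal R$. It follows that $f_1$ and $f_2$ are injective, and that $f_2f_1$ identifies $\mathcal I(N,m)$ with this subspace.

In this subspace, the elements killed by all of $H_1(\Sigma)$ are the multiples of $\omega$. Finally, $\omega=\mu(c_0)\xi_{c'}$ for a curve $c'\subset\Sigma$ with $c_0\cdot c'=1$. ∎

### 3.3. The vanishing

**Proposition 3.2.** *We have $j\iota\pi r=0$. Consequently*
$$\operatorname{rk}u+\operatorname{rk}v\ge n_0.$$

*Proof.* Let $(W,\nu)$ be the composite cobordism from $P_{-1}(a)$ to $P_1(b)$. All four handles are attached inside $Z$. Thus
$$W=\big((P\smallsetminus\operatorname{int}Z)\times[0,1]\big)\cup E,$$
and $\nu$ is a product on the first piece.

The boundary of $E$ consists of $-Z_{-1}(a)$, $Z_1(b)$ and two copies of $F\times[0,1]$. Reversing orientation turns $-1$-surgery into $+1$-surgery. Hence $\partial E=N$, and $\nu$ meets it in $m$.

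Shrink $E$ slightly into the interior of $W$. Its complement is a cobordism from $P_{-1}(a)\sqcup N$ to $P_1(b)$; call its map $\Theta$. The copies of $F$ in the three ends are homologous. By (I1), for $y\in\mathcal I(P_{-1}(a),m)$ we have, up to a constant,
$$j\iota\pi r(y)=\Theta(y\otimes e),$$
where $e$ is the component in $\mathcal I(N,m)$ of the relative invariant of $E$.

The level $P(a,b)$ contains a copy of $\hat\Sigma$ lying inside $E$. It has trivial normal bundle, meets $\nu$ once, and is homologous to $F$ in $E$. Remove its neighbourhood $\hat\Sigma\times D^2$ from $E$. This shows that $e$ lies in the image of a cobordism map
$$\mathcal I(\hat\Sigma\times S^1,m)\to\mathcal I(N,m),$$
which intertwines $\mu(c)$ for all $c\in H_1(\Sigma)$. The source is one-dimensional by (I3), so these odd operators vanish on it. They therefore kill $e$.

By Lemma 3.1, $e=\mu(c_0)e'$ for some $e'$. For $y$ homogeneous mod 2 we obtain
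$$\Theta(y\otimes e)=\pm\mu(c_0)\,\Theta(y\otimes e').$$
This is zero, because $c_0$ is null-homologous in $X\subset P_1(b)$.

For the inequality, (2) and the surjectivity of $\pi$ give $\dim\operatorname{im}(\pi r)\ge n_0-\operatorname{rk}u$. Likewise (3) and the injectivity of $\iota$ give $\dim\ker(j\iota)\le\operatorname{rk}v$. We have just shown that the first space is contained in the second. ∎

## 4. The first differentials and dual knots

In Sections 4 and 5, $K\subset S^3$ and $\Sigma$ has minimal genus. Let $K_k\subset S^3_{1/k}(K)$ be the core of the surgery, with $K_0=K$. Put
$$h_k(s)=\dim KHI(K_k,s),\qquad h_k=h_k(g-1).$$
These dimensions satisfy $h_k(s)=h_k(-s)$.

Let $\Gamma_\ell(i)$ be the sutured instanton homology of $-X$ with two sutures of slope $-\ell$, in grading $i$. Let $A(s)$ be the corresponding group for meridional sutures. Thus
$$\dim A(s)=h_0(s),\qquad\dim\Gamma_{\pm1}(s)=h_{\mp1}(s).$$
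We use the following facts, due to Baldwin–Sivek, Li and Li–Ye; see [LY1, §4] and [LY2]. The last one is from [GLW].

**(B1)** $\Gamma_\ell(i)=0$ for $|i|>g+\frac{|\ell|-1}2$, and $\dim\Gamma_\ell(i)=\dim\Gamma_\ell(-i)$.

**(B2)** For each $\ell\in\mathbb Z$ there are bypass exact triangles
$$\Gamma_\ell(i\pm\tfrac12)\xrightarrow{\psi_\pm}\Gamma_{\ell+1}(i)\xrightarrow{\sigma_\pm}A(i\mp\tfrac\ell2)\xrightarrow{\partial_\pm}\Gamma_\ell(i\pm\tfrac12).$$

**(B3)** Up to nonzero scalars, $\sigma_\pm\psi_\mp=\sigma_\pm$ and $\psi_\mp\partial_\pm=\partial_\pm$.

**(B4)** The total dimensions satisfy $|\dim\Gamma_{\ell+1}-\dim\Gamma_\ell|=1$.

Facts (B1)–(B3) also hold for every $K_k$.

By (B3), the maps $d^\pm=\sigma_\pm\partial_\pm:A(s)\to A(s\pm1)$ are independent of $\ell$ up to scalars. Their transposes are the two first differentials on $KHI(K)$, as defined in [BLY]. Put
$$\rho_+=\operatorname{rk}\big(d^+|_{A(g-1)}\big),\qquad\rho_-=\operatorname{rk}\big(d^-|_{A(g)}\big).$$

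**Lemma 4.1.**

1. *For all $k$, $|h_{k+1}-h_k|\le2n$.*
2. *$h_{\mp1}=h_0+2n-2\rho_\pm$.*

*Proof.* Index the gradings by their distances from the top and the bottom:
$$Q(x,y)=\Gamma_{x+y+1-2g}\big(\tfrac{y-x}2\big).$$
Then $\dim Q(x,y)=\dim Q(y,x)$, and the triangles become
$$Q(x-1,y)\xrightarrow{\psi_+}Q(x,y)\xrightarrow{\sigma_+}A(g-x)\xrightarrow{\partial_+}Q(x-1,y),$$
$$Q(x,y-1)\xrightarrow{\psi_-}Q(x,y)\xrightarrow{\sigma_-}A(y-g)\xrightarrow{\partial_-}Q(x,y-1).$$

Since $Q(-1,2g)=0$, the map $\sigma_+:Q(0,2g)\to A(g)$ is an isomorphism. The two triangles at $(x,y)=(1,2g)$ then give
$$\dim Q(1,2g)=h_0+n-2\rho_+,\qquad h_{-1}=\dim Q(1,2g)+n-2\varepsilon,\tag{4}$$
where $\varepsilon$ is the rank of $\sigma_-:Q(1,2g)\to A(g)$.

In particular $h_{-1}(g)=h_0(g)$. Since $0\le\rho_+,\varepsilon\le n$, also $|h_{-1}-h_0|\le2n$. Applying this to each $K_k$ proves part 1.

We claim that $\varepsilon=0$ for $K\subset S^3$. The map $\psi_+$ into $Q(x,y)$ is an isomorphism for $x>2g$, and $\psi_-$ is one for $y>2g$. Hence $\dim\Gamma_{\ell+1}-\dim\Gamma_\ell=\dim Q(2g,2g)$ for large $\ell$. By (B4), $Q(2g,2g)\cong\mathbb C$.

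By (B3), the map defining $\varepsilon$ factors through
$$Q(2g-1,2g)\xrightarrow{\psi_+}Q(2g,2g)\xrightarrow{\sigma_-}A(g).$$
If both arrows were nonzero, exactness would give $\dim Q(2g-1,2g)=n+1$ and $\dim Q(2g,2g-1)=n-1$. This contradicts symmetry. So $\varepsilon=0$, and (4) gives the formula for $h_{-1}$.

The dual spaces $\Gamma_{-\ell}(i)^*$ and $A(s)^*$ also satisfy (B1)–(B4), with transposed maps and the two signs exchanged. In that system the grading-raising differential is the transpose of $d^-$. The same argument gives the formula for $h_1$. ∎

## 5. Proofs of Theorems A and B

Let $\delta\subset T$ be parallel to $\partial T$. It is isotopic in $P$ to a Seifert-framed longitude of $K$. So $P_{1/k}(\delta)$ is the manifold $P$ built from $K_k$. By the definition in [KM1, §7.6],
$$KHI(K_k,s)=\mathcal I_s(P_{1/k}(\delta),a).$$

We may replace $a$ here by $m+a$. Indeed, a twist along the torus $b\times S^1$ in the circle direction sends $[a]$ to $[m+a]$. It changes $[F]$ by $\pm[b\times S^1]$, and $\mu(b\times S^1)$ is nilpotent by (I3). By symmetry we may also use $m+b$.

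Zero-surgery gives $P_0(\delta)=Y_0\#T^3$. There $[F]=[\hat\Sigma]+[\hat T]$, where $\hat T$ is the capped-off torus, and $\mu(\hat T)$ is nilpotent. Put
$$z(s)=\dim\mathcal I_s(P_0(\delta),m+a)=\dim\mathcal I_s(P_0(\delta),m+b).$$
These are the graded dimensions of the framed instanton homology $I^\sharp(Y_0,m)$, and $z(s)=z(-s)$. Baldwin and Sivek show by excision that the even and odd parts of the top summand each have dimension $n_0$ [BS2, §4]. Thus
$$z(g-1)=2n_0.\tag{5}$$

Apply (I2) to $\delta$, with $w=m+a$ or $w=m+b$. Put the extra core on a term other than $P$ and $P_0(\delta)$; it is null-homologous there. We obtain exact triangles
$$\mathcal I_s(P_0(\delta),w)\to KHI(K_{k+1},s)\to KHI(K_k,s)\to\mathcal I_s(P_0(\delta),w).\tag{6}$$

**Lemma 5.1.** $h_{-1}+h_1\le2h_0+2n_0$.

*Proof.* For $k=-1$ and $k=0$, the triangles (6) contain maps
$$u_\delta:\mathcal I(P_0(\delta),m+a)\to\mathcal I(P,m+a),\qquad v_\delta:\mathcal I(P,m+b)\to\mathcal I(P_0(\delta),m+b).$$
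By exactness and (5),
$$h_{-1}+h_1=2h_0+4n_0-2(\operatorname{rk}u_\delta+\operatorname{rk}v_\delta).$$
By Proposition 3.2, it suffices to show that $v$ factors through $v_\delta$ and $u$ factors through $u_\delta$.

Let $W_b$ and $W_\delta$ be the traces of zero-surgery on $b$ and $\delta$ in $P$. In $P_0(b)$ the curve $\delta$ is a 0-framed unknot, since the punctured torus it bounds compresses to a disk. We may therefore add to $W_b$ a 2-handle along $\delta$ and a cancelling 3-handle. Attaching the handle along $\delta$ first gives
$$W_b=W_\delta\cup_{P_0(\delta)}W'.$$

It remains to compare 2-cycles. Let $\nu$ be the one defining $v$. The four surfaces
$$F,\quad a\times S^1,\quad b\times S^1,\quad\hat T$$
span both $H_2(P_0(\delta);\mathbb F_2)$ and $H_2(W_\delta;\mathbb F_2)$. The first three come from $P$. The last bounds in $W'$, because it compresses to the attaching sphere of the 3-handle.

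Thus $\nu\cap P_0(\delta)$ has the same mod 2 intersection numbers as $m+b$, and we may arrange that it equals $m+b$. Now $\nu\cap W_\delta$ differs from the 2-cycle defining $v_\delta$ by a closed cycle. That cycle is homologous into $P_0(\delta)$, so it can be moved into $W'$. The composition law shows that $v$ factors through $v_\delta$.

The cobordisms defining $u$ and $u_\delta$ are the corresponding traces turned around, with $a$ in place of $b$. The same argument applies to them. ∎

**Lemma 5.2.** $n_0\le n$.

*Proof.* We use two known results. First, $\dim I^\sharp(S^3_{1/k}(K))\le\sum_sh_k(s)$ [LY1]. Second, there are integers $r_0$ and $\nu^\sharp$ such that
$$\dim I^\sharp(S^3_{1/k}(K))=kr_0+|1-k\nu^\sharp|$$
for all $k\ge1$ [BS3].

By (6), $h_{k+1}(s)-h_k(s)\le z(s)$ for all $s$. For $s=\pm(g-1)$ we use instead the bound $2n$ from Lemma 4.1. Let $\kappa$ be the number of these gradings, so $\kappa=1$ if $g=1$ and $\kappa=2$ otherwise. Comparing growth rates as $k\to\infty$ and using (5) gives
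$$r_0+|\nu^\sharp|\le\sum_sz(s)-2\kappa(n_0-n).$$

On the other hand, the framed surgery triangle for $S^3$, $Y_0$ and $S^3_1(K)$ gives
$$\sum_sz(s)\le1+r_0+|1-\nu^\sharp|\le r_0+|\nu^\sharp|+2.$$
Hence $\kappa(n_0-n)\le1$. This proves the lemma for $g\ge2$.

For $g=1$ it suffices to show that $n_0\equiv n\pmod2$. Let $a_1$ be the coefficient of $t$ in the symmetrized Alexander polynomial. Then $n\equiv a_1\pmod 2$ by [KM2].

By Floer's triangle and Casson's surgery formula, $I(Y_0)_m$ has Euler characteristic $\pm\Delta_K''(1)=\pm2a_1$. This group is the sum of its $(0,2)$- and $(0,-2)$-eigenspaces [KM1, Corollary 7.2]. They are isomorphic as mod 2 graded spaces, because $\mu(\mathrm{pt})$ has degree 4. Hence $n_0\equiv a_1\pmod 2$. ∎

**Proof of Theorem B.** Lemmas 4.1, 5.1 and 5.2 give
$$2h_0+4n-2(\rho_++\rho_-)=h_{-1}+h_1\le2h_0+2n.$$
Hence $\rho_++\rho_-\ge n$.

Facts (B1)–(B4) are unchanged when the grading is negated and the signs are exchanged. So Lemma 4.1 also shows that $d^-|_{A(1-g)}$ has rank $\rho_+$, and that $d^+|_{A(-g)}$ has rank $\rho_-$. Therefore each of $d^+$ and $d^-$ has total rank at least $n$. Transposing gives the statements about $d_1^\pm$.

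Finally, $d^+$ and $d^-$ commute up to a nonzero scalar [LY2, II, §6.2]. Since $d^+$ vanishes on $A(g)$, so does $d^+d^-$. Thus $h_0\ge\rho_++\rho_-\ge n$. ∎

**Proof of Theorem A.** By [BLY, Theorem 1.4], there are nonzero scalars $c_\pm$ and an exact triangle
$$KHI(K)\xrightarrow{\ \theta=c_+d_1^++c_-d_1^-\ }KHI(K)\to I^\sharp(S^3,K;\mathbb C)\to KHI(K).$$
The map $\theta$ reverses the parity of the Alexander grading. Its rank is therefore the sum of its ranks on the two parity classes. One class contains grading $g$ and the other contains grading $g-1$. By Theorem B, $\operatorname{rk}\theta\ge n$, so
$$\dim I^\sharp(S^3,K;\mathbb C)\le2\dim KHI(K)-2n.$$

Over $\mathbb F_2$, the unreduced group has twice the dimension of the reduced group $I^\natural$. Over $\mathbb C$, the reduced group is $KHI(K)$. As recorded in [BLY, (1.1)–(1.2)], this gives
$$\dim I^\sharp(S^3,K;\mathbb F_2)\ge2\dim KHI(K).$$

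By the universal coefficient theorem, the dimensions over $\mathbb F_2$ and $\mathbb C$ differ by twice the number of even-order cyclic summands of $I^\sharp(S^3,K;\mathbb Z)$. There are therefore at least $n$ such summands. ∎

## 6. Proof of Theorem C

In this section $n=\dim\widehat{HFK}(K,g)$, and $\rho_\Psi,\rho_\Phi$ are the two ranks in Theorem C.

Let $B\subset\#^2(S^1\times S^2)$ be the Borromean knot. Its knot complex has zero differential and a one-dimensional top group [OS, §9]. Replacing $K$ by $K\#B$ therefore leaves $n$, $\rho_\Psi$ and $\rho_\Phi$ unchanged. We make this replacement and write $g\ge2$ for the new genus. Condition $(*)$ still holds. Put $h=\dim\widehat{HFK}(K,g-1)$ for the new knot.

**Step 1: Section 3 in monopole theory.** Let $\Lambda$ be the mod 2 Novikov field, and let $\Lambda_w$ be the local system defined by a 1-cycle $w$. Put
$$\mathcal H(M,w)=\bigoplus_{\langle c_1(\mathfrak s),F\rangle=2g-2}HM(M,\mathfrak s;\Lambda_w).$$
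All these spin$^c$ structures are nontorsion. We omit $w$ when it is null-homologous, since the local system is then trivial. Each input to Section 3 has a known counterpart.

- Functoriality holds, including empty and disconnected ends and the action of $H_1$ [KM4], [KM1, §2].
- The surgery triangle holds with any 1-cycle in the knot exterior, and no extra core [KMOS, Theorem 5.12].
- $\mathcal H(\hat\Sigma\times S^1)\cong\Lambda$ [KM1, §2].
- $\mathcal H(M)\cong HF^+(M,g-1)\otimes\Lambda$, compatibly with the action of $H_1$ [KLT]. Since $F$ has genus at least 3, [OS, Theorem 9.3] shows that $\mathcal H(F\times S^1)$ is the module in Lemma 2.1.

We need only specify the cycles. Omit $m$ throughout. In (2) use a parallel copy $a'\subset T$ of $a$, and in (3) use a parallel copy $b'$ of $b$. These are null-homologous in $P_{-1}(a)$ and $P_1(b)$, and they bound disks in $D(a,a)$ and $D(b,b)$.

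Capping their traces with those disks gives a 2-chain supported in $E$. Its boundary $b'-a'$ is null-homologous in $N$. The proofs of Lemma 3.1 and Proposition 3.2 now apply as written. They give
$$\operatorname{rk}u+\operatorname{rk}v\ge\dim\mathcal H(Y_0)=n,$$
where the equality is [OS, Corollary 4.5].

The groups $\mathcal H(P,a)$ and $\mathcal H(P,b)$ are the monopole knot homology of $K$ in grading $g-1$ [KM1, §5]. This is isomorphic to $\widehat{HFK}(K,g-1)\otimes\Lambda$ by [Le] and [BS4]; see [LY4] for the grading. The triangles extending (2) and (3), together with (1), therefore give
$$\dim\mathcal H(P_{-1}(a))+\dim\mathcal H(P_1(b))\le2(h+2n)-2n=2h+2n.\tag{7}$$

**Step 2: computing the left side.** The two manifolds are the zero-surgeries on $K\#J$ and $K\#\bar J$. Here $J\subset S^1\times S^2$ is the genus-one fibered knot whose monodromy is one Dehn twist, and $\bar J$ is its mirror.

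The groups $\widehat{HFK}(J,s)$ have dimensions $1,2,1$. Indeed, the Alexander polynomial is $t-2+t^{-1}$, and the surgery triangle relating $J$ to the trefoil and the unknot bounds the middle dimension by 2. The groups lie over the torsion spin$^c$ structure, because the exterior of $J$ contains a nonseparating torus.

Since $\dim\widehat{HF}(S^1\times S^2)=2$, there is exactly one vertical differential. It has length one by [BV, §2]. By the symmetry of the knot complex, exactly one of
$$\Psi:\widehat{HFK}(J,1)\to\widehat{HFK}(J,0),\qquad\Phi:\widehat{HFK}(J,0)\to\widehat{HFK}(J,1)$$
is nonzero. Mirroring exchanges the two cases.

Let $L$ be $K\#J$ or $K\#\bar J$, of genus $g+1$, and let $C$ be its reduced knot complex. The ambient manifold has $HF_{\rm red}=0$, and $g-1>0$. By the zero-surgery formula (see [OS, §4] and [Ni]), $HF^+$ of the zero-surgery in grading $g-1$ has the dimension of $H_*(C\{i<0,\ j\ge g-1\})$. This subquotient complex is
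$$\widehat{HFK}(L,g+1)\xrightarrow{\Psi_L}\widehat{HFK}(L,g)\xrightarrow{\Phi_L}\widehat{HFK}(L,g+1),$$
with a possible further arrow from the first term to the last. The three terms have dimensions $n$, $h+2n$ and $n$.

By the Künneth formula, for one choice of $L$ the map $\Psi_L$ is injective and $\Phi_L$ has rank $\rho_\Phi$. For the other, $\Phi_L$ is surjective and $\Psi_L$ has rank $\rho_\Psi$. Whatever the further arrow is, the total differential has rank $n+\rho_\Phi$ in the first case and $n+\rho_\Psi$ in the second. So (7) reads
$$2h+4n-2(\rho_\Phi+\rho_\Psi)\le2h+2n.$$
Hence $\rho_\Phi+\rho_\Psi\ge n$.

**Step 3: conclusion.** Return to the original knot. The symmetry of $\widehat{HFK}$ exchanges $\Phi$ and $\Psi$, so both are nonzero. The relation $\partial^2=0$ gives $\Phi\Psi=\Psi\Phi$, which vanishes on the top grading. Therefore
$$\dim\widehat{HFK}(K,g-1)\ge\rho_\Phi+\rho_\Psi\ge n.\qquad∎$$
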